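\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\Im{\mathrm{Im}\,}\def\d{\mathrm{d}}\def\e{\varepsilon}
\newcommand{\proof}{\noindent Proof : }
\newcommand{\cond}[1]{\medskip\noindent\textbf{\underline{Condition $#1$}} : }

\begin{document}

\begin{center}
{\Large\bf Non-integrable twist maps with a convergent\\[2pt] Birkhoff normal form.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f$ be a real analytic area-preserving map with a Diophantine elliptic fixed point. Krikorian asked whether $f$ is analytically integrable when its Birkhoff normal form is convergent and non-degenerate. We show that the answer is negative: every convergent non-linear normal form is the normal form of an analytic map with no non-constant analytic first integral. The map is built by inserting, at resonances outside the real plane, complex-valued potentials that the normal form cannot detect. Examples with positive definite torsion follow in every even dimension.
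\end{abstract}

\section{Introduction and statement of the results}

Let $f$ be a germ of real analytic area-preserving map of $(\R^2,0)$ whose derivative at $0$ is the rotation of angle $\omega$, with $\omega/2\pi$ irrational. Put $s=(x^2+y^2)/2$. For a real series $\Omega(s)=\omega+O(s)$, let $B_\Omega$ be the map which rotates each circle $\{s=\mathrm{const}\}$ by the angle $\Omega(s)$. By Birkhoff's theorem, there is a unique formal series $\Omega$ such that $f$ is conjugate to $B_\Omega$ by a formal area-preserving transformation tangent to the identity. We call $B_\Omega$ the \textit{normal form} of $f$. It is \textit{non-degenerate}, and $f$ is a \textit{twist map}, if $\Omega'(0)\neq0$.

If a normalizing transformation converges, then so does $\Omega$, and $f$ is \textit{analytically integrable}: it has a non-constant analytic first integral near $0$. The normal form may also converge when the transformation is not known to. This paper is about the following question.

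\medskip
\noindent{\bfseries If $\boldsymbol{\omega}$ is Diophantine and the normal form is convergent and non-degenerate, is $\boldsymbol{f}$ analytically integrable?}
\medskip

This is Question 3 in the arXiv version of Krikorian's paper \cite{K}, where it is recorded as open for maps of the plane. A version for flows, without the non-degeneracy assumption, is in the problem list of Fayad and Krikorian \cite{FK}. We will answer the question negatively.

In general the normalizing transformation diverges \cite{Si}, and so does the normal form \cite{PM,K}. When the normal form does converge, several results point to rigidity. If $\Omega$ is constant and $\omega$ is Diophantine, then $f$ is analytically linearizable, by the theorem of Bruno and R\"ussmann (see \cite{R}). For twist maps, Krikorian \cite{K} proved that convergence makes the complement of the invariant circles much smaller than it is in general. De la Llave and Saprykina \cite{LS} obtained a convergent normalization for a class of Hamiltonians with zero frequency. In the opposite direction, the closest work is that of Farr\'e and Fayad \cite{FF}. They found unstable Diophantine tori with a convergent normal form, but their flows have at least three degrees of freedom and their normal forms are degenerate.

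Our starting point comes from scattering theory. Christiansen \cite{C} and Autin \cite{A} showed that a complex potential whose weights for a circle action all have the same sign does not move the scattering poles of the Laplacian. Related isospectral potentials are due to Gasymov \cite{G} and to Guillemin and Uribe \cite{GU}. Such a potential $V$ shifts the weights, so none of its powers has a component of weight zero:
\begin{equation}\label{mom}
\int_0^{2\pi}V(\theta)^n\,\d\theta=0\qquad\textrm{for all } n\geq1 .
\end{equation}
We use the same mechanism in classical mechanics. Call \textit{resonance} a value $s=a$ where $\Omega(a)/2\pi$ is rational. We will see that a potential satisfying (\ref{mom}) can be inserted at a resonance without changing the dynamics around it, and that it forces every holomorphic first integral to be critical at $a$.

The difficulty is that $f$ must be real, while a real-valued solution of (\ref{mom}) is zero. For this reason we only use resonances of the complexified map which do not meet the real plane. For a twist map these are the resonances with $a<0$. There, for odd denominators, reality becomes an antipodal symmetry of $V$. This symmetry still excludes weights of a single sign, but it is compatible with (\ref{mom}). The following result may be of separate interest.

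\begin{proposition}\label{prop}
For every $T>0$ there is a non-constant $2\pi$-periodic function $V$, holomorphic near $\{|\Im\theta|\leq T\}$, which satisfies (\ref{mom}) and $V(\bar\theta+\pi)=\overline{V(\theta)}$.
\end{proposition}

We insert such potentials at a sequence of resonances tending to $0$. This is done by changing the complex structure of $\C^2$ and applying the Newlander--Nirenberg theorem. That way of producing analytic dynamics is not ours: it is used in the realization of analytic invariants \cite{M} and in Berger's construction of analytic pseudo-rotations \cite{B}. We obtain:

\begin{thm}\label{main}
Let $\Omega$ be any non-constant real analytic germ at $0$ with $\Omega(0)/2\pi$ irrational, for example $\Omega(s)=\omega+s$. There is a germ $f$ of real analytic area-preserving map of $(\R^2,0)$ such that:
\begin{itemize}
\item[1.] $f=\xi\circ B_\Omega\circ\xi^{-1}$, where $\xi$ is a $C^\infty$ area-preserving germ, tangent to the identity and analytic outside $0$. In particular, the normal form of $f$ is $B_\Omega$.
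\item[2.] Every first integral of $f$ which is analytic near $0$ is constant. In particular, every formal normalizing transformation of $f$ diverges.
\end{itemize}
\end{thm}

Together with the Bruno--R\"ussmann theorem, this decides in the plane which normal forms are rigid.

\begin{cor}
Let $\Omega$ be a real analytic germ with $\Omega(0)/2\pi$ Diophantine. All real analytic area-preserving germs with normal form $B_\Omega$ are analytically integrable if and only if $\Omega$ is constant.
\end{cor}

\begin{rem}
The maps of Theorem \ref{main} are smoothly integrable, which agrees with the estimates of \cite{K}. The invariant circle enclosing the area $2\pi s$ has rotation angle exactly $\Omega(s)$. Hence even the analyticity of Mather's minimal action, discussed after Question 3 in \cite{K}, does not give analytic integrability at a fixed point. An analytic Hamiltonian which is smoothly but not analytically integrable was found by Gorni and Zampieri \cite{GZ}, at a degenerate equilibrium.
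\end{rem}

In the last section we deduce counterexamples with positive definite torsion for symplectic maps of $\R^{2d}$, for every $d$ and every non-resonant frequency vector. We do not treat the versions of the question for invariant tori or for equilibria of autonomous flows.

\section{Framework and conditions}

We fix $\Omega$ as in Theorem \ref{main} and write $B=B_\Omega$. Let $(x,y)\in\C^2$ and
\[z=\frac{x+iy}{\sqrt2},\qquad w=\frac{x-iy}{\sqrt2},\qquad s=zw,\qquad P_r=\{|z|<r,\ |w|<r\}.\]
We denote by $J_0$ the standard complex structure of $\C^2$, by $\sigma_0$ the form $\d x\wedge\d y$, and by $\tau(z,w)=(\bar w,\bar z)$ the conjugation whose fixed set is $\R^2$. Fix $\rho>0$ such that $\Omega$ is holomorphic near $\{|s|\leq\rho^2\}$. On $P_\rho$ we have $B(z,w)=(e^{i\Omega(s)}z,e^{-i\Omega(s)}w)$.

The real plane lies in $\{s\geq0\}$. Where $s\notin[0,+\infty)$ we use coordinates $(\theta,s)$, with $\theta\in\C/2\pi\Z$, defined by
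\[z=\sqrt{-s}\,e^{i\theta},\qquad w=-\sqrt{-s}\,e^{-i\theta},\]
with the principal square root. In these coordinates
\begin{equation}\label{coord}
\sigma_0=\d s\wedge\d\theta,\qquad B(\theta,s)=(\theta+\Omega(s),s),\qquad \tau(\theta,s)=(\bar\theta+\pi,\bar s).
\end{equation}
The flow of a Hamiltonian $H$ is given by $\dot\theta=\partial_sH$, $\dot s=-\partial_\theta H$.

The first condition describes the resonances that we use.

\cond{A} $a\notin[0,+\infty)$, $|a|<\rho^2$, $\Omega'(a)\neq0$, and $\Omega(a)=2\pi p/q$ with $p\in\Z$ and $q$ a positive odd integer.

\begin{lemma}\label{res}
There is a sequence $(a_j)_{j\geq1}$ of points satisfying Condition $A$ with $|a_{j+1}|\leq|a_j|/4$.
\end{lemma}

\proof Write $\Omega=\Omega(0)+ct^m$, where $c\neq0$ is real, $m\geq1$, and $t=s+O(s^2)$ is a real analytic local coordinate. For $t_0$ small, the arc $t\in e^{i\pi/m}(0,t_0)$ avoids $\{s\geq0\}$. On this arc $\Omega$ is real and strictly monotone, and $\Omega'\neq0$. It remains to note that the fractions with odd denominator are dense. $\square$

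\medskip
For a twist map we have $m=1$, and the $a_j$ are negative numbers. The next two conditions concern the potentials.

\cond{B_{T,q}} $V$ is non-constant, $2\pi/q$-periodic, holomorphic near $\{|\Im\theta|\leq T\}$, and satisfies (\ref{mom}).

\cond{C} $V(\bar\theta+\pi)=\overline{V(\theta)}$.

\medskip
Condition $C$ will be required only at real resonances. We use two examples.
\begin{itemize}
\item The function $V=e^{iq\theta}$ satisfies Condition $B_{T,q}$ for all $T$, because it shifts the weights as in \cite{C,A}. We use it when $a$ is not real.
\item Let $W$ be given by Proposition \ref{prop} on the strip $\{|\Im\theta|\leq qT\}$. Since $q$ is odd, $q\pi=\pi$ modulo $2\pi$, so $V(\theta)=W(q\theta)$ satisfies Conditions $B_{T,q}$ and $C$. We use it when $a<0$.
\end{itemize}

\section{Antipodal symmetry}

We prove Proposition \ref{prop}. For a potential with positive weights, (\ref{mom}) can be seen by moving the circle of integration towards $\Im\theta=+\infty$, where the potential is small. No such circle is available under Condition $C$, since the involution $\iota(\theta)=\bar\theta+\pi$ exchanges the two ends of the cylinder $\C/2\pi\Z$. We use instead a contour which goes far towards both ends and is invariant under $\iota$.

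\subsection{A potential which is small along a contour}

Let
\[\gamma(t)=t+i(T+5)\cos t,\qquad t\in\R/2\pi\Z .\]
Then $\iota(\gamma(t))=\gamma(t+\pi)$. Let $D$ be a closed disc with centre $\theta_0=i(T+4)$ and radius $\beta<1$, so small that $D$ lies strictly below $\gamma$. Then $\iota(D)$ lies strictly above $\gamma$. In this section $C$ denotes constants which depend only on $T$ and $\beta$.

In the variable $e^{i\theta}$, the complement of $\gamma\cup D\cup\iota(D)$ in the Riemann sphere has two components, one containing $0$ and the other $\infty$. Consider the function equal to $0$ near $\gamma$, to $u(\theta)=2(\theta-\theta_0)/\beta$ near $D$, and to $\overline{u\circ\iota}$ near $\iota(D)$. By Runge's theorem, it is a uniform limit of trigonometric polynomials on $\gamma\cup D\cup\iota(D)$. We may replace an approximation $U$ by $(U+\overline{U\circ\iota})/2$. So, for every $\kappa\in(0,1)$, there is a trigonometric polynomial $U$ with
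\begin{equation}\label{runge}
U\circ\iota=\overline U,\qquad |U|\leq\kappa\ \textrm{ on }\gamma,\qquad |U-u|\leq\kappa\ \textrm{ on }D .
\end{equation}
Since $|u|=2$ on $\partial D$, Rouch\'e's theorem shows that $U(D)$ contains the closed unit disc. In particular $U$ is not constant.

\subsection{Correction of the moments}

Let $\mathcal H$ be the Hilbert space of square integrable holomorphic functions on the cylinder $\{|\Im\theta|<T+2\}$. For a polynomial $Q$ with $Q(0)=0$, we define a continuous linear form on $\mathcal H$ by
\[\ell_Q(\eta)=\int_0^{2\pi}Q(U(\theta))\,\eta(\theta)\,\d\theta .\]

\begin{lemma}\label{dual}
If $\kappa$ is small enough, then $|\ell_Q(1)|\leq C\kappa\,\|\ell_Q\|$ for all such $Q$.
\end{lemma}

\proof Let $M$ be the maximum of $|Q|$ on the closed unit disc. By the Schwarz lemma and (\ref{runge}), $|Q\circ U|\leq\kappa M$ on $\gamma$. Moving the contour, we get
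\begin{equation}\label{one}
|\ell_Q(1)|=\Big|\int_\gamma Q(U)\,\d\theta\Big|\leq C\kappa M .
\end{equation}
For $\alpha\in\partial D$, let $\eta_\alpha(\theta)=\cot\frac{\theta-\alpha}2$. These functions are bounded by $C$ on $\gamma$ and on $\{|\Im\theta|<T+2\}$. The pole $\alpha$ lies above the real circle and below $\gamma$, so the residue theorem gives
\[\ell_Q(\eta_\alpha)=\int_\gamma Q(U)\,\eta_\alpha\,\d\theta+4\pi i\,Q(U(\alpha)).\]
As $U(D)$ contains the closed unit disc, the maximum principle yields
\[M\leq\max_{\partial D}|Q\circ U|\leq C\|\ell_Q\|+C\kappa M .\]
For small $\kappa$ the last term is absorbed by the left side, so $M\leq C\|\ell_Q\|$. We conclude with (\ref{one}). $\square$

\medskip
The $\ell_Q$ form a linear subspace of the dual of $\mathcal H$. On it, the linear form $\ell\mapsto-\ell(1)$ has norm at most $C\kappa$. By the Hahn--Banach theorem and reflexivity, there is $\eta\in\mathcal H$ with $\|\eta\|\leq C\kappa$ and $\ell_Q(\eta)=-\ell_Q(1)$ for all $Q$. This means that
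\begin{equation}\label{eta}
\int_0^{2\pi}U^n\,(1+\eta)\,\d\theta=0\qquad\textrm{for all } n\geq1 .
\end{equation}
Conjugating (\ref{eta}) and translating by $\pi$, we see that $\overline{\eta\circ\iota}$ is also a solution. Taking the average of the two, we may assume $\eta\circ\iota=\bar\eta$. The mean value $\eta_0$ of $\eta$ on the real circle is then real. Moreover $|\eta|\leq C\kappa$ on $\{|\Im\theta|\leq T+1\}$.

Let $\psi$ be the primitive of $\eta-\eta_0$ with mean value zero. It is periodic and $\psi\circ\iota=\bar\psi$. Put
\[\Theta(\theta)=\theta+\frac{\psi(\theta)}{1+\eta_0},\qquad\textrm{so that}\qquad \Theta'=\frac{1+\eta}{1+\eta_0}.\]
The map $\Theta$ commutes with $\iota$, and its $C^1$ distance to the identity on $\{|\Im\theta|\leq T+1\}$ is at most $C\kappa$. For small $\kappa$, it is therefore injective there, and its image contains $\{|\Im\theta|<T+\frac12\}$. We set $V=U\circ\Theta^{-1}$. This function is non-constant and satisfies Condition $C$. The image of the real circle under $\Theta$ is homotopic to that circle, so by (\ref{eta}),
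\[\int_0^{2\pi}V^n\,\d\theta=\int_0^{2\pi}U^n\,\Theta'\,\d\theta=0\qquad\textrm{for all } n\geq1 .\]
This proves Proposition \ref{prop}.

\begin{rem}
The function $V$ cannot be a trigonometric polynomial. Indeed, by Duistermaat and van der Kallen \cite{DK}, a trigonometric polynomial satisfying (\ref{mom}) has all its weights of one sign. Note also where the translation by $\pi$ was used. For the ordinary symmetry $\theta\mapsto\bar\theta$, the contour $\gamma$ and its mirror image would enclose $D$, and (\ref{runge}) would contradict the maximum principle.
\end{rem}

\section{Non-integrable maps with a given normal form}

We now prove Theorem \ref{main}. Consider triples $(J,\sigma,b)$ made of a smooth almost complex structure, a smooth complex $2$-form and a smooth map. We call such a triple \textit{holomorphic} if the Nijenhuis tensor of $J$ vanishes, $\sigma$ is closed and of type $(2,0)$ for $J$, and $b$ preserves $J$ and $\sigma$ wherever this makes sense. We call it \textit{real} if
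\[\tau^*J=-J,\qquad \tau^*\sigma=\bar\sigma,\qquad \tau\circ b\circ\tau=b .\]
The triple $(J_0,\sigma_0,B)$ has both properties. We are going to modify it near the resonances.

\subsection{Perturbation near one resonance}\label{local}

Let $a$ satisfy Condition $A$, and put
\[K(s)=\int_a^s\big(\Omega(t)-\Omega(a)\big)\,\d t .\]
We choose $\delta\in(0,1)$ with $9\delta<|a|/4$ such that the disc $\{|s-a|\leq9\delta\}$ has the following properties. It is contained in $\{|s|<\rho^2\}\setminus[0,+\infty)$, and it does not meet $\R$ if $a$ is not real. On it, $|K'|\leq1$ and $K'$ vanishes only at $a$.

Next we choose $T\geq1$ such that $|\Im\theta|\leq T$ on $P_\rho\cap\{|s-a|\leq9\delta\}$. We take a potential $V$ satisfying Condition $B_{T+3,q}$, and also Condition $C$ if $a$ is real. For small $\e\geq0$ let
\[K_\e(\theta,s)=K(s)+\e V(\theta).\]
Let $f_\e$ be the time-one map of $K_\e$, followed by the translation $\theta\mapsto\theta+2\pi p/q$. It is holomorphic and symplectic near $\{|\Im\theta|\leq T+1,\ |s-a|\leq8\delta\}$, and $f_0=B$.

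On the annulus $\{\delta/2\leq|I-a|\leq9\delta\}$ we have $K'(I)\neq0$. Hence there are $\mu_0>0$ and a function $\nu(I,\mu)$, holomorphic for $I$ near this annulus and $|\mu|\leq\mu_0$, such that
\begin{equation}\label{nu}
K(\nu(I,\mu))=K(I)-\mu,\qquad \nu(I,0)=I,\qquad |\nu(I,\mu)-I|\leq\delta/2 .
\end{equation}
By local uniqueness and analytic continuation in $\mu$, we have $\nu(\nu(I,\mu),-\mu)=I$ when $\delta\leq|I-a|\leq8\delta$. We always take $\e$ so small that $|\e V|<\mu_0$ on $\{|\Im\theta|\leq T+3\}$.

The next lemma says that the potential cannot be detected from this annulus.

\begin{lemma}\label{conj}
For small $\e$ there is a holomorphic symplectic map $h_\e$, defined near
\[Z=\{(\varphi,I)\ ;\ |\Im\varphi|\leq T+2,\ \delta\leq|I-a|\leq8\delta\},\]
which tends to the identity in $C^\infty(Z)$ as $\e\to0$ and has the following properties.
\begin{itemize}
\item[1.] $f_\e\circ h_\e=h_\e\circ B$ on $\{|\Im\varphi|\leq T,\ \delta\leq|I-a|\leq7\delta\}$.
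\item[2.] If $(\theta,s)=h_\e(\varphi,I)$, then $I=\nu(s,-\e V(\theta))$.
\item[3.] If $a$ is real, then $h_\e$ and $f_\e$ commute with $\tau$.
\end{itemize}
\end{lemma}

\proof Write $\nu(I,\mu)-I=\sum_{n\geq1}c_n(I)\mu^n$. By (\ref{mom}),
\[\int_0^{2\pi}\big(\nu(I,\e V(\theta))-I\big)\,\d\theta=\sum_{n\geq1}c_n(I)\,\e^n\int_0^{2\pi}V^n\,\d\theta=0 .\]
So the integrand has a $2\pi/q$-periodic primitive $S(\theta,I)$ in $\theta$, which we take with mean value zero. The function $S$ is holomorphic and is $O(\e)$ for $|\Im\theta|\leq T+3$ and $\delta/2\leq|I-a|\leq9\delta$. For small $\e$, the relations
\[s=I+\partial_\theta S(\theta,I),\qquad \varphi=\theta+\partial_IS(\theta,I)\]
define a holomorphic map $h_\e:(\varphi,I)\mapsto(\theta,s)$ near $Z$. It tends to the identity with all its derivatives, by Cauchy's estimates. It is symplectic because
\[\d s\wedge\d\theta=(1+\partial_I\partial_\theta S)\,\d I\wedge\d\theta=\d I\wedge\d\varphi .\]

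The first relation reads $s=\nu(I,\e V(\theta))$. This gives property 2, and also $K_\e\circ h_\e=K$ by (\ref{nu}). Thus $h_\e$ conjugates the flows of $K$ and $K_\e$. Since $|K'|\leq1$, the orbits of $K$ starting in the set of property 1 stay in $Z$ up to time $1$. As $h_\e$ commutes with the translation by $2\pi/q$, property 1 follows.

If $a$ is real, then $K$ and $\nu$ commute with complex conjugation. Condition $C$ and (\ref{coord}) give $K_\e\circ\tau=\overline{K_\e}$ and $S\circ\tau=\overline S$, which prove property 3. $\square$

\medskip
Let $\chi(I)$ be a smooth real function of $|I-a|$, equal to $0$ for $|I-a|\leq2\delta$ and to $1$ for $|I-a|\geq3\delta$. In the coordinates $(\varphi,I)$, we define
\[g_\e=\mathrm{id}+\chi\cdot(h_\e-\mathrm{id})\qquad\textrm{on }\{|\Im\varphi|\leq T+2,\ |I-a|\leq8\delta\}.\]
This map tends to the identity in $C^\infty$. For small $\e$ it is a diffeomorphism onto its image, and it moves points by less than $\delta$. On $\{|\Im\varphi|\leq T,\ |I-a|\leq7\delta\}$ we can then set
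\begin{equation}\label{triple}
J_\e=g_\e^*J_0,\qquad \sigma_\e=g_\e^*\sigma_0,\qquad b_\e=g_\e^{-1}\circ f_\e\circ g_\e .
\end{equation}
This triple is holomorphic, since it is the pull-back of $(J_0,\sigma_0,f_\e)$. It tends to $(J_0,\sigma_0,B)$ in $C^\infty$ as $\e\to0$. Where $|I-a|\geq3\delta$ we have $g_\e=h_\e$, so by Lemma \ref{conj} the triple is \textit{equal} to $(J_0,\sigma_0,B)$ there. We extend it by $(J_0,\sigma_0,B)$ to the rest of $P_\rho$.

If $a$ is real, then $g_\e$ commutes with $\tau$, so the triple is real. If $a$ is not real, we also modify it over the disjoint disc $\{|s-\bar a|\leq7\delta\}$, where we take $(-\tau^*J_\e,\overline{\tau^*\sigma_\e},\tau b_\e\tau)$. In both cases we have a real holomorphic triple on $P_\rho$, which we still denote by $(J_\e,\sigma_\e,b_\e)$.

\subsection{Persistence of the normal form}

We apply this construction to each point $a_j$ of Lemma \ref{res}. We obtain radii $\delta_j$, maps $g_j$, and triples $(J_j,\sigma_j,b_j)$ for $j\geq1$. We choose each $\e_j>0$ so small that $J_j-J_0$, $\sigma_j-\sigma_0$ and $b_j-B$ have $C^j(P_\rho)$ norm at most $2^{-j}$, in the coordinates $(z,w)$. Then
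\[J=J_0+\sum_{j\geq1}(J_j-J_0),\qquad \sigma=\sigma_0+\sum_{j\geq1}(\sigma_j-\sigma_0),\qquad b=B+\sum_{j\geq1}(b_j-B)\]
are $C^\infty$ on $P_\rho$.

The discs of radius $9\delta_j$ used for different $j$ are disjoint, and they accumulate only at $s=0$. Each $b_j$ maps the part of $P_\rho$ where it differs from $B$ into the region over its own discs, if $\e_j$ is small. So the identities which define a real holomorphic triple hold for $(J,\sigma,b)$ on the dense set $\{s\neq0\}$. By continuity they hold everywhere. Moreover $(J,\sigma,b)=(J_0,\sigma_0,B)$ at $0$, and in a complex neighbourhood of every other point of $\R^2\cap P_\rho$.

The Newlander--Nirenberg theorem \cite{NN} states that a $C^\infty$ almost complex structure with vanishing Nijenhuis tensor admits local $C^\infty$ holomorphic coordinates. So there is a germ of diffeomorphism $\xi$ of $(\C^2,0)$ with $\xi^*J_0=J$. Since $J(0)=J_0$, we may assume $\d\xi(0)=\mathrm{id}$. Replacing $\xi$ by $(\xi+\tau\xi\tau)/2$, we may also assume that $\xi$ commutes with $\tau$.

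A closed form of type $(2,0)$ is holomorphic. Hence $\sigma=\xi^*(A\,\d x\wedge\d y)$, where $A$ is holomorphic, real on $\R^2$, and $A(0)=1$. After composing $\xi$ with
\[(x,y)\longmapsto\Big(\int_0^xA(t,y)\,\d t,\ y\Big),\]
we have $\xi^*\sigma_0=\sigma$. We now define
\[f=\xi\circ b\circ\xi^{-1}.\]
This germ is holomorphic for $J_0$, preserves $\sigma_0$ and commutes with $\tau$. Its restriction to $\R^2$ is therefore real analytic and area-preserving.

On $\R^2$ we have $b=B$ and $\sigma=\sigma_0$. So the restriction of $\xi$ to $\R^2$ is a smooth area-preserving conjugacy between $B$ and $f$. It is analytic outside $0$, because $J=J_0$ near the other real points. Its Taylor series at $0$ is a formal normalizing transformation, so the normal form of $f$ is $B$. This proves the first part of Theorem \ref{main}.

\subsection{Absence of first integrals}

Let $\widetilde F$ be a first integral of $f$ which is analytic near $0$. We may assume that it is real on $\R^2$. Extend it holomorphically and put $F=\widetilde F\circ\xi$. For small $r$, the function $F$ is bounded and $J$-holomorphic on $P_r$. We choose $r$ so that the circle $\{|s|=r^2\}$ meets none of the discs of radius $9\delta_j$.

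\subsubsection{Outside the resonances}

Let $Y$ be the punctured disc $\{0<|s|<r^2\}$ with the closed discs of radius $3\delta_j$ around the points $a_j$ and $\bar a_j$ removed. It is open and connected. The fibres of $s$ in $P_r$ over $Y$ are annuli, so the open set $O=P_r\cap\{s\in Y\}$ is also connected. On $O$ we have $J=J_0$, so $F$ is holomorphic there in the usual sense.

On $\R^2$ the function $F$ is invariant under $B$. Since $\Omega(s)/2\pi$ is irrational for a dense set of $s>0$, the restriction of $F$ to $\R^2$ is invariant under all rotations. Thus the holomorphic function $(z\partial_z-w\partial_w)F$ vanishes on $O\cap\R^2$, and hence on $O$. It follows that
\[F=G(s)\qquad\textrm{on } O,\]
where $G$ is holomorphic and bounded on $Y$, and $G(\bar s)=\overline{G(s)}$.

\subsubsection{Inside the resonances}

\begin{lemma}\label{crit}
For all large $j$, the function $G$ extends holomorphically to $\{|s-a_j|\leq3\delta_j\}$, and $G'(a_j)=0$.
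\end{lemma}

\proof We drop the index $j$ and use the notation of Section \ref{local}. Let $\theta$ be real and $|s-a|\leq5\delta$. The point $(\varphi,I)=g^{-1}(\theta,s)$ satisfies $|\Im\varphi|<1$ and $|I|\leq2|a|$, so it lies in $P_r$ when $j$ is large. By (\ref{triple}), $F\circ g^{-1}$ is holomorphic for $J_0$. Hence the function
\[s\longmapsto F(g^{-1}(\theta,s))\]
is holomorphic near the whole disc $\{|s-a|\leq5\delta\}$.

On the circle $|s-a|=5\delta$ we have $4\delta\leq|I-a|\leq6\delta$. There $g=h_\e$ and $F(\varphi,I)=G(I)$. By property 2 of Lemma \ref{conj},
\[F(g^{-1}(\theta,s))=G\big(\nu(s,-\e V(\theta))\big).\]
For integers $k\geq0$, consider the functions
\[M_k(\mu)=\oint_{|s-a|=5\delta}(s-a)^k\,G(\nu(s,-\mu))\,\d s .\]
They are holomorphic for $|\mu|<\mu_0$, by (\ref{nu}). By Cauchy's theorem they vanish on $\e V(\R)$. This is an infinite compact subset of $\{|\mu|<\mu_0\}$, because $\e>0$ and $V$ is not constant. So every $M_k$ vanishes identically.

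By (\ref{nu}), the derivative of $\nu(s,-\mu)$ with respect to $\mu$ at $\mu=0$ is $1/K'(s)$. The equalities $M_k(0)=M_k'(0)=0$ therefore read
\[\oint_{|s-a|=5\delta}(s-a)^k\,G(s)\,\d s=\oint_{|s-a|=5\delta}(s-a)^k\,\frac{G'(s)}{K'(s)}\,\d s=0\qquad\textrm{for all } k\geq0 .\]
So the Laurent series of $G$ and $G'/K'$ on $\{3\delta<|s-a|<9\delta\}$ contain no negative powers, and both functions extend holomorphically to the disc. Since $K'(a)=0$, we get $G'(a)=0$. $\square$

\medskip
By symmetry, $G$ also extends across the discs around the points $\bar a_j$, for large $j$. By the maximum principle, these extensions are bounded by $\sup_Y|G|$. Thus $G$ is holomorphic and bounded in a punctured neighbourhood of $0$, and it extends holomorphically to $0$. Its derivative vanishes at the points $a_j\to0$, so $G$ is constant. Hence $F$ and $\widetilde F$ are constant.

Finally, if a normalizing transformation $\Phi$ of $f$ were convergent, then $s\circ\Phi^{-1}$ would be a non-constant analytic first integral. Theorem \ref{main} is proved.

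\section{Symplectic maps in higher dimension}

On $\R^{2d}$ we put $s_l=(x_l^2+y_l^2)/2$. A vector $\omega\in\R^d$ is \textit{non-resonant} if $k\cdot\omega\notin2\pi\Z$ for all $k\in\Z^d\setminus\{0\}$. This includes all Diophantine vectors.

\begin{thm}
Let $d\geq1$ and let $\omega\in\R^d$ be non-resonant. There is a germ $f$ of real analytic symplectic map of $(\R^{2d},0)$ whose Birkhoff normal form is the time-one map of
\[N=\sum_{l=1}^d\Big(\omega_ls_l+\frac12s_l^2\Big),\]
and whose analytic first integrals near $0$ are all constant.
\end{thm}

\proof For each $l$, let $f_l=\xi_lB_l\xi_l^{-1}$ be given by Theorem \ref{main} with $\Omega(s)=\omega_l+s$. Put
\[f=f_1\times\dots\times f_d,\qquad \xi=\xi_1\times\dots\times\xi_d .\]
Then $\xi$ is smooth, symplectic and tangent to the identity, and $\xi^{-1}f\xi$ is the time-one map of $N$. This gives the normal form.

Let $F$ be an analytic first integral of $f$. The vector $(\omega_l+s_l)_{1\leq l\leq d}$ is non-resonant for a dense set of $(s_1,\dots,s_d)$, and on the corresponding tori all orbits are dense. By continuity, $F\circ\xi$ is invariant under the rotations of each factor separately. So, when the other variables are fixed, $F$ is an analytic first integral of $f_l$ in the variables $(x_l,y_l)$. By Theorem \ref{main} it does not depend on these variables. As $l$ is arbitrary, $F$ is constant. $\square$

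\end{document}
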